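# Single-Exponential Bounds for Intertwines

Claude

*Autonomous unpublished manuscript*

**Abstract.** An intertwine of two graphs is a minor-minimal graph containing both as minors. Intertwines govern the excluded minors of a union of minor-closed classes, and their topological variant is the subject of the intertwining conjecture of Lovász, Milgram, and Ungar. Robertson and Seymour proved this conjecture constructively, but their bound is enormous, and single-exponential bounds have been known only in special cases.

We show that every intertwine, and every topological intertwine, of two graphs of size at most $h$ has size $2^{\mathrm{poly}(h)}$. We also construct intertwines of size $2^{\Omega(h/\log h)}$, so the bound is optimal up to the polynomial in the exponent. Our starting point is the recent theorem of Cavallaro, Gorsky, Kreutzer, Thilikos, and Wiederrecht that bounds the treewidth of a graph with a vital linkage. We show how to pass from treewidth to size at a quasi-polynomial cost, where earlier arguments pay an exponential one. As consequences, we obtain single-exponential bounds for the excluded minors of unions and for folio-preserving minors.

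## 1 Introduction

Every minor-closed class of graphs has finitely many excluded minors [RS04], but the proof does not say how large they are. This question is difficult even for the most basic operations on classes. The excluded minors of an intersection can be read off from those of the two classes. For a union, one has to understand the minimal graphs that contain two given graphs at once.

### 1.1 The size of an intertwine

The *size* of a graph is its number of vertices plus its number of edges. An *intertwine* of $H_1,\dots,H_m$ is a graph that contains each $H_i$ as a minor and has no proper minor with this property. *Topological intertwines* are defined in the same way using topological minors.

**The intertwining conjecture.** Lovász, Milgram, and Ungar conjectured that two graphs have only finitely many topological intertwines. A constructive proof appears in Graph Minors XXI [RS09], as an application of the Vital Linkage Theorem.

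Reasonable bounds have been obtained in restricted settings. Gupta and Impagliazzo [GI97] gave a single-exponential bound for intertwines that are themselves planar. Lagergren [Lag98] gave a single-exponential bound for intertwines of two trees and a triple-exponential bound for intertwines of two planar graphs. The related problem of computing the excluded minors of a union was studied in [CDD+00] and shown to be solvable in [AGK08].

**From treewidth to size.** A *linkage* is a set of vertex-disjoint paths, and its *order* is their number. The ends of the paths are its *terminals*, and the set of pairs of ends is its *pattern*. A linkage is *vital* if it spans the graph and no other linkage has the same pattern.

The *bidimensionality* $\mathsf{bidim}(G,T)$ of a set $T\subseteq V(G)$ is the largest $b$ such that $G$ has a model of the $(b\times b)$-grid in which every branch set meets $T$. Cavallaro, Gorsky, Kreutzer, Thilikos, and Wiederrecht [CGK+26] proved that a vital linkage of order $k$, whose terminals have bidimensionality $b$, forces treewidth at most $\mathrm{poly}(k)\cdot2^{\mathrm{poly}(b)}$.

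This does not by itself determine the size of intertwines. The arguments of [Lag98, RS09] look for two separators on which the linkages behave alike. The number of possible behaviours is exponential in the width, so this route gives nothing better than a double-exponential bound.

### 1.2 Our results

A *rooted graph* comes with a list of vertices, its *roots*, which may repeat and which count towards its size. In a minor model of one rooted graph in another, the $i$th root of the host must lie in the branch set of the $i$th root. Ordinary graphs are those without roots.

**Theorem 1.1.** *Every intertwine of $m$ rooted graphs of size at most $h$ has size at most $m^2\cdot2^{\mathrm{poly}(h)}$. Every topological intertwine of two graphs of size at most $h$ has size at most $2^{\mathrm{poly}(h)}$.*

The theorem follows from a statement about rerouting. A *meeting* of two linkages is a component of their intersection.

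**Theorem 1.2.** *Let $\mathcal P$ and $\mathcal Q$ be linkages of order at most $k$ in a graph $G$, and let $b$ be the bidimensionality of the terminals of $\mathcal P$. Then $G$ has two linkages with the same patterns as $\mathcal P$ and $\mathcal Q$ that have at most $2^{\mathrm{poly}(b)\log^2(k+1)}$ meetings. In particular, $2^{\mathrm{poly}(k)}$ meetings suffice.*

Chekuri and Chuzhoy [CC15] proved a bound of $O(k^4)$ when only the two sets of ends of each linkage must be preserved, and not their pairing.

**Some consequences.** The *$d$-folio* of a rooted graph is the set of its rooted minors with at most $d$ edges and at most $d$ non-root vertices.

**Corollary 1.3.**

1. *If the excluded minors of the minor-closed classes $\mathcal G_1,\dots,\mathcal G_m$ have size at most $h$, then those of $\mathcal G_1\cup\dots\cup\mathcal G_m$ have size at most $m^2\cdot2^{\mathrm{poly}(h)}$.*
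2. *Every graph with $k$ roots has a rooted minor of size $2^{\mathrm{poly}(k+d)}$ with the same $d$-folio.*

The closest result to the second statement that we know is due to Włodarczyk and Zehavi [WZ23]. For a planar graph, they construct a graph that realises the same linkage patterns and has size polynomial in $k$ and the treewidth.

**Optimality.** The exponential growth is necessary.

**Theorem 1.4.** *There are planar graphs with two realisable patterns of order $k$ such that any two linkages with these patterns have $2^{\Omega(k)}$ meetings. For all large $h$, there are two graphs of size at most $h$ that have an intertwine, and a topological intertwine, of size $2^{\Omega(h/\log h)}$.*

### 1.3 Proof overview

We use both the theorem of [CGK+26] and its way of counting. That paper cuts a linkage into exponentially many pieces and pays only polynomially for their number, charging the exponential cost to a structural parameter. We do the same, with the order $t$ of an excluded clique minor as the parameter.

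**Ladders and defects.** A minimal instance of Theorem 1.2 reduces to a graph in which both linkages are vital and share no edge. Consider one of them. After deleting $O(k^2)$ vertices, the edges between any two of its remaining pieces form a monotone ladder. We call a closed walk a *defect* if it reverses the direction of these ladders or allows the pieces to be permuted cyclically.

**Few routes, few defects.** A cyclic permutation of $p$ pieces, performed $p$ times, is the identity. Vitality therefore forbids many disjoint defects along the same route. Defects may be exponentially long in $k$, so we cannot afford to count all routes. Instead we show that, once the shorter defects are gone, only about $\ell^{O(t^3)}$ routes of length $\ell$ per piece need to be considered. After logarithmically many rounds, all defects of length at most $r$ have been removed by deleting $k^2\cdot2^{O(t^3\log^2r)}$ vertices.

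**No room left.** If the graph is much larger than its treewidth $w$, it has a region of size $\mathrm{poly}(w)$ with a small boundary and no defects. An argument of [CC15] shows that such a region cannot carry both linkages. Finally, [CGK+26] bounds $\log w$ and $t$.

### 1.4 Organisation

Section 2 derives Theorem 1.1 and Corollary 1.3 from Theorem 1.2. Section 3 collects our tools. Sections 4 and 5 treat a single vital linkage, and Section 6 proves Theorem 1.2. Section 7 gives the lower bounds, and Section 8 lists open questions.

## 2 From linkages to intertwines

Graphs are finite and simple, paths may consist of one vertex, and we identify a linkage with the union of its paths. All implicit constants and polynomials are absolute. In this section we assume Theorem 1.2.

**Observation 2.1.** *If $G'$ is a minor of $G$, then at most $|E(G')|$ edges $e$ of $G$ have the property that $G'$ is a minor of neither $G-e$ nor $G/e$.*

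*Proof.* Fix a model of $G'$, with one edge of $G$ representing each edge of $G'$. Any other edge can be contracted if its ends lie in one branch set, and deleted otherwise. ∎

*Proof of Theorem 1.1.* First let $G$ be an intertwine or a topological intertwine of $H_1$ and $H_2$. For $i=1,2$, choose a subgraph $M_i$ witnessing that $G$ contains $H_i$, together with a set $T_i$ of $O(h)$ vertices, as follows.

- In the topological case, $M_i$ is a subdivision of $H_i$ and $T_i$ is its set of branch vertices.
- In the minor case, $M_i$ consists of a tree for each branch set and an edge for each edge of $H_i$. Mark the roots, the ends of these edges, and one vertex of each tree. Prune the trees until all leaves are marked. Let $T_i$ consist of the marked vertices and the vertices of degree at least three in the trees.

Let $T=T_1\cup T_2$. Then $\mathcal L_i=M_i-T$ is a linkage of order $O(h)$ in $G-T$. Replacing it by a linkage of $G-T$ with the same pattern gives another witness. By Theorem 1.2, we may thus assume that $\mathcal L_1$ and $\mathcal L_2$ have at most $2^{\mathrm{poly}(h)}$ meetings. By minimality, $G=M_1\cup M_2$.

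Let $U$ consist of $T$, the terminals of both linkages, and the ends of all meetings. Every other vertex has degree two. No path of $\mathcal L_i$ has three consecutive vertices outside $U$, since suppressing the middle one would preserve both witnesses. Hence $|V(G)|\le5|U|$ and $|E(G)|\le2|V(G)|+O(h)$, as required.

Now let $G$ be an intertwine of $H_1,\dots,H_m$. For every edge $e$ there are indices $i,j$ such that $G-e$ does not contain $H_i$ and $G/e$ does not contain $H_j$. Some minor of $G$ is an intertwine of $H_i$ and $H_j$. By the first part and Observation 2.1, each pair $(i,j)$ therefore accounts for at most $2^{\mathrm{poly}(h)}$ edges. Finally, minimality leaves at most $h$ isolated vertices that are not roots. ∎

*Proof of Corollary 1.3.* An excluded minor $G$ of the union contains an excluded minor $H_i$ of each $\mathcal G_i$. Every proper minor of $G$ lies in some $\mathcal G_i$, so $G$ is an intertwine of $H_1,\dots,H_m$.

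For the second statement, take a minimal rooted minor with the same $d$-folio. It is an intertwine of the $2^{\mathrm{poly}(k+d)}$ members of that folio. ∎

## 3 Preliminaries

**Proposition 3.1** ([CGK+26, Theorem 1.2 and Lemma 8.3]). *Let $G$ have a vital linkage of order at most $k$ whose terminals have bidimensionality $b$. Then $\mathsf{tw}(G)\le\mathrm{poly}(k)\cdot2^{\mathrm{poly}(b)}$, and $G$ has no $K_t$-minor for some $t=O(b^2)$.*

The second assertion is stated there as the existence of an irrelevant vertex in a large clique minor, which vitality rules out. Note that $b^2\le2k$. The bound $t=O(k)$, which suffices for Theorem 1.1, goes back to [RS95, (6.1)].

**Proposition 3.2** (Alon [Alo98]). *Consider a finite family of sets, each a union of at most $d$ intervals of a linear order. If no $\nu+1$ of them are pairwise disjoint, then some set of at most $2d^2\nu$ points meets them all.*

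We apply this to subpaths of a linkage, by listing its paths one after another. We also use three standard facts.

- An $n$-vertex graph without a $K_t$-minor has at most $2^tn$ edges (Mader).
- A set system on $n$ points that shatters no $t$-set has at most $(n+1)^t$ members (Sauer–Shelah).
- An $n$-vertex graph of treewidth at most $w$ has a set of at most $(w+1)n/r$ vertices whose deletion leaves components with at most $r$ vertices each.

**Traces.** The following count adapts the sampling method of Clarkson and Shor [CS89]. A version for abstract hypergraphs appears in [AKP21].

**Lemma 3.3.** *Let $G$ have no $K_t$-minor, and let $\ell\ge2$. Let $\mathcal J$ and $\mathcal F$ each be a family of pairwise disjoint connected subgraphs. The* trace *of $F\in\mathcal F$ is the set of members of $\mathcal J$ that it meets. Then there are at most $|\mathcal J|\cdot\ell^{O(t^2)}$ non-empty traces of size at most $\ell$.*

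*Proof.* Discard the members of $\mathcal F$ with larger traces. For $\mathcal J'\subseteq\mathcal J$, let $\Delta(\mathcal J')$ be the graph on $\mathcal J'$ in which $J$ and $J'$ are adjacent if some trace intersects $\mathcal J'$ in exactly $\{J,J'\}$. The corresponding member of $\mathcal F$ contains a $J$–$J'$ path whose interior avoids all members of $\mathcal J'$. Different edges use different members of $\mathcal F$, so $\Delta(\mathcal J')$ is a minor of $G$. In particular, the traces shatter no $t$-set.

Let $\Lambda$ be the graph on $\mathcal J$ in which two members are adjacent if they lie in a common trace. Given $\mathcal J'$, form $\mathcal J''$ by keeping each member independently with probability $1/\ell$. An edge of $\Lambda[\mathcal J']$ is an edge of $\Delta(\mathcal J'')$ with probability at least $\ell^{-2}(1-1/\ell)^{\ell-2}\ge1/(3\ell^2)$. The expected number of edges of $\Delta(\mathcal J'')$ is at most $2^t|\mathcal J'|/\ell$. Hence $\Lambda[\mathcal J']$ has at most $3\cdot2^t\ell|\mathcal J'|$ edges.

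We can therefore order $\mathcal J$ so that each member has at most $D=6\cdot2^t\ell$ later neighbours in $\Lambda$. The traces with a given first member lie in a common set of size at most $D+1$, so there are at most $(D+2)^t$ of them. ∎

**Rigid linkages.** Let the paths of a linkage $\mathcal L$ be directed, and write $v^-$ for the predecessor of $v$. The *descent digraph* of $\mathcal L$ has vertex set $V(\mathcal L)$. Whenever $v^-$ exists, it has

- the arc $v\to v^-$, and
- an arc $u\to v^-$ for every edge $uv\notin E(\mathcal L)$ with $u\in V(\mathcal L)$.

We call $\mathcal L$ *rigid* if this digraph is acyclic. Rigidity is preserved when we restrict both the graph and the linkage to a set of vertices.

## 4 Cutting a vital linkage into ladders

Throughout Sections 4 and 5, $G$ is a graph without a $K_t$-minor, where $t\ge3$, and $\mathcal P$ is a vital linkage of order at most $k$ in $G$. We fix a reference direction for each path. The edges outside $\mathcal P$ are *rungs*. Each rung joins two different paths, since otherwise it would give a shortcut.

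For $Z\subseteq V(G)$, the components of $\mathcal P-Z$ are the *$Z$-strands*, or just *strands*. There are at most $k+|Z|$ of them. For a set $S$ of strands, $G[S]$ is the subgraph induced by their vertices.

### 4.1 Shifts and signs

Let $J_1,\dots,J_p$ be disjoint subpaths of $\mathcal P$, directed arbitrarily, with $p\ge2$ and indices taken modulo $p$. A *shift* is a set of rungs $u_iv_i$, for $1\le i\le p$, such that $u_i\in J_i$, $v_i\in J_{i+1}$, and $u_{i+1}$ strictly precedes $v_i$.

**Lemma 4.1.** *There are no shifts $X_1,\dots,X_p$ such that, on every $J_i$ and for every $a<p$, the ends of $X_a$ strictly precede those of $X_{a+1}$.*

*Proof.* Suppose there are. Start at the first vertex of $J_i$ and walk forwards. On reaching a vertex $u_j$ of one of the shifts, take its rung and continue forwards on $J_{j+1}$. This route uses one rung from each shift, so it ends at the last vertex of $J_{i+p}=J_i$. The $p$ routes are disjoint. Substituting them for $J_1,\dots,J_p$ gives a second linkage with the pattern of $\mathcal P$. ∎

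Two disjoint rungs between the same two paths are *parallel* if they appear in the same order on both paths, and *crossing* otherwise. The next lemma reflects the ladder structure of vital linkages of order two [MWZ12].

**Lemma 4.2.** *There is a set $Z_0$ of at most $4k^2$ vertices such that no two $Z_0$-strands are joined by both a parallel pair and a crossing pair.*

*Proof.* Fix two paths $P,P'\in\mathcal P$. Call $I\cup I'$ *mixed* if $I\subseteq P$ and $I'\subseteq P'$ are subpaths joined by pairs of both kinds. Suppose that two mixed sets are disjoint. Direct $P'$ so that they appear in the same order on $P$ and $P'$. Each of them then carries a shift with $p=2$, contrary to Lemma 4.1.

By Proposition 3.2, eight vertices meet all mixed sets. Take the union over all pairs of paths. ∎

Give a rung $e$ of $G-Z_0$ the *sign* $\sigma(e)=-1$ if the two $Z_0$-strands containing its ends are joined by a crossing pair, and $\sigma(e)=+1$ otherwise. From now on every set $Z$ contains $Z_0$, so the following holds.

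> **(M)** All rungs between two given strands have the same sign. Two disjoint ones are parallel if this sign is $+1$, and crossing if it is $-1$.

### 4.2 Defects

A *tour* of *length* $p\ge1$ is a closed walk $I_1e_1I_2e_2\cdots I_pe_p$ in $G-Z$, where the $e_i$ are rungs and the *segments* $I_i$ are subpaths of strands. Its *itinerary* is the sequence of strands containing $I_1,\dots,I_p$. It is *simple* if these strands are distinct. We distinguish two kinds of tours.

- A tour is *twisted* if $\prod_i\sigma(e_i)=-1$.
- A tour is a *switch* if every segment has an edge and $\delta_{i+1}=\sigma(e_i)\delta_i$ for all $i$. Here $\delta_i=+1$ if $I_i$ is traversed in the reference direction, and $\delta_i=-1$ otherwise.

A *defect* is a tour of either kind. The set $Z$ is *$r$-clean* if $G-Z$ has no defect of length at most $r$. There are no tours of length one, and (M) excludes defects of length two. Thus $Z_0$ is $2$-clean.

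The *hull* of a subgraph $F$ of $G-Z$ is the union, over the strands $J$ that meet $F$, of the shortest subpath of $J$ containing $V(F)\cap V(J)$.

**Lemma 4.3.** *For every defect $T$ there is a simple defect, of no greater length, whose vertices lie in the hull of $T$.*

*Proof.* Take a shortest defect $T'$ whose vertices lie in the hull of $T$. Suppose that its segments $I_i$ and $I_j$ lie on the same strand. We can split $T'$ there into two shorter tours, closing each along that strand within the hull. Neither is twisted. Hence $T'$ is not twisted, so it is a switch, and $\delta_i=\delta_j$.

Order the strand in the direction $\delta_i$, and assume by symmetry that $I_i$ ends no earlier than $I_j$. Then $I_j$ starts strictly before $I_i$ ends. Close the walk $e_iI_{i+1}\cdots e_{j-1}$ by the subpath from the start of $I_j$ to the end of $I_i$. This gives a shorter switch, a contradiction. ∎

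**Lemma 4.4.** *A family of pairwise disjoint simple defects with a common itinerary $J_1,\dots,J_p$ has fewer than $2p$ members.*

*Proof.* Consider two members. On each $J_i$, the segment of one precedes that of the other. By (M), this order is kept from $J_i$ to $J_{i+1}$ if the sign between them is $+1$, and reversed if it is $-1$. The product of the signs is therefore $+1$, and all members are switches.

If there are $2p$ members, then $p$ of them have the same $\delta_1$, and hence the same $\delta_i$ for all $i$. Direct each $J_i$ against $\delta_i$. The rungs of each of these members form a shift, and the members appear in the same order on every $J_i$. This contradicts Lemma 4.1. ∎

**Lemma 4.5.** *If $Z$ is $r$-clean, then any set $S$ of at most $r$ strands can be directed so that both it and its reverse are rigid.*

*Proof.* Form the signed graph on $S$ in which two strands are adjacent if a rung joins them. A negative cycle would give a twisted tour of length at most $r$. Hence there is a map $\varepsilon\colon S\to\{\pm1\}$ with $\sigma(e)=\varepsilon(J)\varepsilon(J')$ for every rung $e$ between $J,J'\in S$.

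Direct the strands according to $\varepsilon$ or to $-\varepsilon$. A directed cycle in the descent digraph would trace out a switch in $G[S]$. Lemma 4.3 would then give a simple defect in $G[S]$, which has length at most $r$. ∎

## 5 Removing short defects

### 5.1 Sweeping through a rigid set

Subgraphs $F_1,F_2,\dots$ of $G[S]$ are *in series* if, on every directed strand of $S$, all vertices of $F_i$ precede all vertices of $F_j$ whenever $i<j$. The next lemma is a form of the known fact that a unique unpaired linkage yields a path-decomposition (see [RS09]).

**Lemma 5.1.** *Let $S$ be a rigid set of $s$ directed strands, and let $\mathcal F$ be a family of pairwise disjoint connected subgraphs of $G[S]$. Then at least $|\mathcal F|/(s+1)$ members of $\mathcal F$ can be ordered so as to be in series.*

*Proof.* Choose a linear order $\prec$ in which the head of every arc of the descent digraph precedes its tail. It increases along each strand.

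Fix a vertex $x$, and let $A=\{u:u\preceq x\}$. Let $B$ contain the first vertex outside $A$ of each strand that has one. If $uv$ is an edge of $G[S]$ with $u\in A$ and $v\notin A$, then $v^-$ does not exist or $v^-\preceq u$. In either case $v\in B$.

Associate with each $F\in\mathcal F$ the $\prec$-interval from its least to its greatest vertex. If this interval contains $x$, then $F$ meets $B\cup\{x\}$. Thus no point lies in more than $s+1$ intervals, and at least $|\mathcal F|/(s+1)$ of the intervals are pairwise disjoint. ∎

**Lemma 5.2.** *Let $S$ be a rigid set of $s$ directed strands. Let $\mathcal F$ be a family of pairwise disjoint directed paths in $G[S]$, each meeting every strand of $S$ in exactly one subpath. Then at least $|\mathcal F|/(2s)^{O(t^3)}$ of them visit the strands in the same order.*

*Proof.* By Lemma 5.1 we may assume that $\mathcal F$ is in series. We may also assume that $|\mathcal F|\ge ts^t$, as otherwise a single path suffices. Split $\mathcal F$ into $ts^t$ blocks of consecutive members, of sizes as equal as possible. For a block $\mathcal B$, let $\Gamma_{\mathcal B}$ be the graph on $S$ in which two strands are adjacent if a rung of a member of $\mathcal B$ joins them. This graph is connected.

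Suppose that every $\Gamma_{\mathcal B}$ contains a tree with at least $t$ leaves. Choose a set $L$ of $t$ leaves of each tree. Then $t$ blocks have the same set $L$. For each of these blocks, take the hull of its union on the strands of the tree outside $L$, and add the rungs representing the tree edges between them. This gives $t$ connected subgraphs, which are disjoint because the blocks are in series. Each avoids the strands of $L$ and is adjacent to all of them. Hence $G$ has a $K_{t,t}$-minor, and so a $K_t$-minor, a contradiction.

Thus some $\Gamma=\Gamma_{\mathcal B}$ has no tree with $t$ or more leaves. Its maximum degree is less than $t$. It has no $t$ disjoint copies of $K_{1,3}$, since these would extend to a spanning tree with at least $t$ leaves. Every vertex of degree at least three lies in or is adjacent to a maximal collection of disjoint copies, so there are at most $4t^2$ such vertices.

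A directed Hamiltonian path of $\Gamma$ is determined by its first vertex, its first edge, and the edge by which it leaves each vertex of degree at least three. There are therefore at most $s\cdot t^{4t^2+1}$ of them. Every member of $\mathcal B$ follows one of these paths, and the lemma follows. ∎

### 5.2 Increasing the scale

**Lemma 5.3.** *Let $Z$ be $r$-clean, where $r\ge2$, and let $\ell=\lfloor3r/2\rfloor$. Then there is an $\ell$-clean set $Z'\supseteq Z$ with $k+|Z'|\le(k+|Z|)\cdot\ell^{O(t^3)}$.*

*Proof.* Let $\mathcal F$ be a largest family of pairwise disjoint defects of length at most $\ell$ in $G-Z$. We may assume that $\mathcal F$ is non-empty. Each member has length at least $r+1\ge3$. By Lemma 3.3, at least
$$\frac{|\mathcal F|}{(k+|Z|)\,\ell^{O(t^2)}}$$
members meet exactly the same set $S$ of strands, and $|S|\le\ell$. We keep only these.

To *thin* the family means to pass to a subfamily containing at least an $\ell^{-O(t^3)}$ fraction of it. We will thin a bounded number of times. All further applications of Lemma 3.3 have $\mathcal J=S$, so each costs one thinning.

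**Separating the hulls.** Cut each member, of length $p$ say, at three of its rungs into three *arcs*, each with $\lfloor p/3\rfloor$ or $\lceil p/3\rceil$ segments. Thin the family so that, for $i=1,2,3$, all $i$th arcs meet the same set $S_i$ of strands.

For $i\ne j$, the $i$th and $j$th arcs of a member, together with the rung between them, form a connected subgraph. It has at most $\lceil2p/3\rceil\le r$ segments, so $|S_i\cup S_j|\le r$. By Lemmas 4.5 and 5.1, we can thin the family so that these subgraphs are in series, for each of the three pairs $\{i,j\}$.

We claim that the hulls of the members are now pairwise disjoint. Otherwise, some vertex $y$ of a member $T'$ lies between two vertices of another member $T$ on a strand $J$. Say $y$ belongs to the $i$th arc of $T'$. Then $J\in S_i$, so the $i$th arc of $T$ has a vertex $x$ on $J$. There is a vertex $x'$ of $T$ on $J$ such that $y$ lies between $x$ and $x'$. For some $j\ne i$, both $x$ and $x'$ belong to the union of the $i$th and $j$th arcs of $T$. This contradicts the series property for $\{i,j\}$.

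**Fixing the itinerary.** Use Lemma 4.3 to replace every member by a simple defect within its hull. The new defects are pairwise disjoint, lie in $G[S]$, and have lengths between $3$ and $\ell$.

Cut them into three arcs as before. Each arc is now a path that meets at most $r$ strands, each in exactly one subpath. By Lemmas 3.3, 4.5 and 5.2, we can thin the family so that, for each $i$, all $i$th arcs visit the same strands in the same order. All members then have the same itinerary. By Lemma 4.4, fewer than $2\ell$ remain.

It follows that the original family satisfies $|\mathcal F|\le(k+|Z|)\cdot\ell^{O(t^3)}$. The vertex set of a defect of length at most $\ell$ is a union of at most $\ell$ subpaths of $\mathcal P$. By Proposition 3.2, some set of at most $2\ell^2|\mathcal F|$ vertices meets all such defects in $G-Z$. Adding it to $Z$ gives $Z'$. ∎

The linear dependence on $|Z|$ allows us to iterate. Starting from $Z_0$ and applying the lemma $O(\log r)$ times, we obtain the main result of this section.

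**Theorem 5.4.** *For every $r\ge2$ there is an $r$-clean set of at most $k^2\cdot2^{O(t^3\log^2r)}$ vertices.*

## 6 Two vital linkages

We first recast the labelling argument of Chekuri and Chuzhoy [CC15] in terms of rigidity.

**Lemma 6.1.** *Let $\mathcal P$ and $\mathcal Q$ be edge-disjoint directed linkages that both span a graph $C$ and have $d$ paths in total. If $\mathcal P$, $\mathcal Q$, and the reverse of $\mathcal Q$ are rigid, then $|V(C)|\le d^4$.*

*Proof.* Let $f(u)$ be the $\mathcal P$-predecessor of the $\mathcal Q$-successor of $u$, when this exists. The map $f$ is injective, and it is undefined on at most $d$ vertices. Moreover, $u\to f(u)$ is an arc of the descent digraph of $\mathcal P$, and $f(u)\to u$ is an arc of that of $\mathcal Q$. So $f$ has no cycles, and it partitions $V(C)$ into at most $d$ chains.

Suppose that distinct vertices $x$ and $y=f^i(x)$ lie on a common path of $\mathcal P$ and on a common path of $\mathcal Q$. Since both descent digraphs are acyclic, $y$ precedes $x$ on $\mathcal P$ and follows $x$ on $\mathcal Q$. Thus any two such vertices of one chain appear in opposite orders on the two linkages.

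Reversing $\mathcal Q$ gives a second partition into at most $d$ chains. In each of these, any two such vertices appear in the same order on $\mathcal P$ and the original $\mathcal Q$. A vertex is therefore determined by its two paths and its two chains. ∎

**Theorem 6.2.** *Let $G$ have treewidth at most $w$ and no $K_t$-minor, where $t\ge3$. If $G$ has two edge-disjoint vital linkages of order at most $k$, then*
$$|V(G)|\le k^2\cdot2^{O(t^3\log^2(w+2))}.$$

*Proof.* Let $n=|V(G)|$ and $r=(6(w+1))^4$, and call the linkages $\mathcal P$ and $\mathcal Q$. Theorem 5.4 gives $r$-clean sets $Z_{\mathcal P}$ and $Z_{\mathcal Q}$ for them. Choose a set $Y$ of at most $(w+1)n/r$ vertices such that every component of $G-Y$ has at most $r$ vertices. Let $W=Y\cup Z_{\mathcal P}\cup Z_{\mathcal Q}$.

For a component $C$ of $G-W$, let $d_C$ be the total number of paths of $\mathcal P-W$ and $\mathcal Q-W$ in $C$. Then $\sum_Cd_C\le2(k+|W|)$. The component $C$ meets at most $r$ strands of $\mathcal P-Z_{\mathcal P}$ and at most $r$ strands of $\mathcal Q-Z_{\mathcal Q}$. Lemmas 4.5 and 6.1 therefore give
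$$|V(C)|\le\min\{r,d_C^4\}\le r^{3/4}d_C.$$
Summing over all components, we obtain
$$n\le|W|+2r^{3/4}(k+|W|)\le3r^{3/4}\big(k+|Y|+|Z_{\mathcal P}|+|Z_{\mathcal Q}|\big).$$
By the choice of $r$, we have $3r^{3/4}|Y|\le n/2$. Hence $n\le6r^{3/4}(k+|Z_{\mathcal P}|+|Z_{\mathcal Q}|)$, which proves the theorem. ∎

*Proof of Theorem 1.2.* Among all pairs of linkages with the given patterns, choose $\mathcal P$ and $\mathcal Q$ so that their union has as few edges as possible. We may assume that they meet.

Let $G^*$ be the multigraph whose vertices are the meetings. It has one edge for each subpath of $\mathcal P$ or $\mathcal Q$ that runs between consecutive meetings. The two linkages give edge-disjoint spanning linkages $\mathcal P^*$ and $\mathcal Q^*$ of $G^*$, each of order at most $k$.

We claim that both are vital. A different linkage with the pattern of $\mathcal P^*$ must omit some edge $e$ of $\mathcal P^*$. Expand its vertices and edges, and add back the parts of $\mathcal P$ not represented in $G^*$. This yields a linkage $\mathcal R\subseteq\mathcal P\cup\mathcal Q$ with the pattern of $\mathcal P$ that uses no edge of the subpath represented by $e$. That subpath has an edge outside $\mathcal Q$, so $\mathcal R\cup\mathcal Q$ has fewer edges than $\mathcal P\cup\mathcal Q$, a contradiction. The same argument applies to $\mathcal Q^*$. In particular, $G^*$ has no parallel edges.

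Extend the first and last meeting on each path of $\mathcal P$ to the corresponding end of that path. This shows that $G^*$ has a minor model in $G$ in which the branch set of each terminal of $\mathcal P^*$ contains a terminal of $\mathcal P$. Hence the terminals of $\mathcal P^*$ have bidimensionality at most $b$.

By Proposition 3.1, we can apply Theorem 6.2 to $G^*$ with $t=O(b^2)$ and $\log(w+2)\le O(\log(k+1))+\mathrm{poly}(b)$. This bounds the number of meetings by $2^{\mathrm{poly}(b)\log^2(k+1)}$. The last assertion follows from $b^2\le2k$. ∎

## 7 An exponential lower bound

We adapt the doubling construction of Adler et al. [AKK+11]. Their graph forces one pattern to use exponentially many strands. We wrap the strands around a cylinder, so that a second pattern is forced to rotate them.

### 7.1 Two patterns on a cylinder

Let $k\ge2$, $N=2^k$, and $M=N/2$. The graph $G_k$ has vertices $(a,x)$ for $0\le a\le M$ and $x\in\mathbb Z_N$. Those with first coordinate $a$ form *ring* $a$. The edges are:

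- *straight* edges $(a,x)(a+1,x)$ and *slanted* edges $(a,x)(a+1,x+1)$, for $a<M$;
- *chords* $(0,3\cdot2^{j-1}-y)(0,3\cdot2^{j-1}+y)$, for $1\le j<k$ and $1\le y<2^{j-1}$;
- *outer* edges $(M,x)(M,-x)$, for $1\le x<N/2$.

The terminals are $s_j=(0,2^{j-1})$ for $1\le j\le k+1$, $t_j=(0,3\cdot2^{j-1})$ for $1\le j<k$, and $t_k=(M,N/2)$ and $t_{k+1}=(M,0)$. Pattern $\tau_1$ pairs $s_j$ with $t_j$ for all $j$. Pattern $\tau_2$ is obtained by exchanging $t_k$ and $t_{k+1}$.

Both patterns are realisable. The straight edges, chords, and outer edges form a subgraph of maximum degree two whose vertices of degree one are the terminals. These edges preserve the largest power of two dividing the second coordinate, so the subgraph contains a linkage with pattern $\tau_1$. Using slanted edges instead rotates the last ring by $N/2$. This preserves the set of outer edges and exchanges $t_k$ with $t_{k+1}$, giving $\tau_2$.

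**Lemma 7.1.** *A linkage with pattern $\tau_1$ uses all straight edges and no slanted edge. A linkage with pattern $\tau_2$ uses all slanted edges and no straight edge. In both cases, cyclically consecutive vertices of a ring lie on different paths.*

*Proof.* Draw $G_k$ in the plane with the rings on concentric circles about a point $o$, and with the chords as straight segments inside ring $0$. Let $\alpha_j$ be the radius to $s_j$, and for $j<k$ let $\gamma_j$ be the radius to $t_j$. No edge crosses $\alpha_j$, and exactly $2^{j-1}-1$ chords cross $\gamma_j$.

Take a linkage with either pattern, and let $L_j$ be its path starting at $s_j$. We prove the following by induction on $j<k$.

> **(A$_j$)** Every chord crossing $\gamma_j$ belongs to one of $L_1,\dots,L_{j-1}$.

Statement (A$_1$) is vacuous. If (A$_j$) holds, then $K_j=\alpha_j\cup L_j\cup\gamma_j$ is a simple closed curve that avoids $L_{j+1},\dots,L_{k+1}$. By the cyclic order of the radii at $o$, the path $L_{j+1}$ lies on one side of $K_j$, which we call the *inside*. The paths $L_{j+2},\dots,L_{k+1}$ lie outside, as do the points of $\gamma_{j+1},\dots,\gamma_{k-1}$ near $o$.

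Now let $2\le i\le k$, and assume (A$_j$) for all $j<i$. Let $\beta$ be a simple curve from a point of $L_i$ to a point outside all of $K_1,\dots,K_{i-1}$. Assume that $\beta$ meets each $K_j$, $j<i$, only in $L_j$.

Mark the two ends of $\beta$. Then, for $j=i-1,\dots,1$ in turn, mark a point of $L_j$ between every two consecutive marks. This is possible because one of the two marks lies on $L_{j+1}$, while the other lies on a path of higher index or is the far end of $\beta$. Thus $K_j$ separates them. We obtain $2^{i-1}-1$ interior marks on $L_1,\dots,L_{i-1}$, and no two consecutive marks lie on the same path.

For $i<k$, take $\beta$ to be $\gamma_i$, run from $t_i$ and stopped just before $o$. The marks account for all chords crossing $\gamma_i$, which proves (A$_i$).

Next, the circle of any ring contains a vertex of $L_k$ and a vertex of $L_{k+1}$. Apply the marking with $i=k$ to both curves into which these vertices divide the circle. This marks $2(2^{k-1}-1)+2=N$ vertices. Hence the whole ring is used, consecutive vertices lie on different paths, and $L_{k+1}$ has exactly one vertex on the ring.

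It follows that no vertex uses both of its edges to a neighbouring ring. Each vertex of rings $1,\dots,M-1$ therefore uses exactly one edge to each side. Since $M\ge2$, the linkage induces a perfect matching between any two consecutive rings. The edges between these rings form a single cycle, so this matching is either all straight or all slanted.

If $\theta\in\{0,\dots,M\}$ of the matchings are slanted, then $L_{k+1}$ ends at $(M,\theta)$. Thus $\theta=0$ for $\tau_1$ and $\theta=M$ for $\tau_2$. ∎

### 7.2 Forgetting the roots

*Proof of Theorem 1.4.* By Lemma 7.1, each vertex of rings $1,\dots,M-1$ is a meeting of any two linkages with patterns $\tau_1$ and $\tau_2$. This proves the first assertion.

For the second, we mark the terminals by non-planar blocks, as in [CGK+26, Section 12]. By Cayley's formula, there are $2k+2$ pairwise non-isomorphic trees on a common number $O(\log k)$ of vertices. Add three universal vertices to each. The resulting *gadgets* are 2-connected, non-planar, and pairwise non-isomorphic. They all have the same numbers of vertices and of edges.

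Obtain $\widehat G$ from $G_k$ by identifying each terminal with one vertex of its own gadget. Let $H_i$ be the disjoint union of the gadgets, together with an edge for each pair of $\tau_i$. Then $H_1$ and $H_2$ have size $O(k\log k)$, and both are topological minors of $\widehat G$.

Consider any minor model of $H_i$ in $\widehat G$. The model of each gadget restricts to a model within one non-planar block of $\widehat G$. Counting vertices and edges shows that this block is the same gadget, and that the model uses all its vertices. The model of each component of $H_i$ thus contains a path joining the corresponding terminals. These paths form a linkage in $G_k$ with pattern $\tau_i$.

Let $e=(a,x)(a+1,x)$ be a straight edge. Every linkage with pattern $\tau_1$ uses $e$, so $H_1$ is not a minor of $\widehat G-e$. In a linkage with pattern $\tau_2$, the vertex $(a+1,x)$ lies on the path through $(a,x-1)$. The ends of $e$ therefore lie on different paths, and so in different branch sets of any model of $H_2$. Hence $H_2$ is not a minor of $\widehat G/e$.

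By Observation 2.1, every minor of $\widehat G$ containing both $H_1$ and $H_2$ has at least $NM=2^{2k-1}$ edges. These minors include an intertwine and a topological intertwine of $H_1$ and $H_2$. Taking $k=\Theta(h/\log h)$ completes the proof. ∎

## 8 Conclusion

### 8.1 Résumé

The largest intertwines of two graphs of size $h$ have size $2^{h^{\Theta(1)}}$, both for minors and for topological minors. Theorem 6.2 shows that, once a clique minor is excluded, passing from treewidth to size costs only a quasi-polynomial. The theorem of [CGK+26] then supplies the treewidth bound.

### 8.2 Other research directions

**The exponent.** A polynomial gap remains between the exponents in Theorems 1.1 and 1.4. Any improvement of Proposition 3.1 carries over through Theorem 6.2.

**Bounded bidimensionality.** For fixed $b$, the bound in Theorem 1.2 is quasi-polynomial in $k$. One logarithm in the exponent comes from the number of rounds in Theorem 5.4. Is the correct bound $\mathrm{poly}(k)\cdot2^{\mathrm{poly}(b)}$?

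**Finding the minor.** Our proof starts from a minimal pair of linkages and gives no efficient way to find one. Can the minor in Corollary 1.3(2) be computed in time $2^{\mathrm{poly}(k+d)}\cdot|V(G)|^{O(1)}$?
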